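\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\pa}{\partial}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\artanh}{artanh}
\numberwithin{equation}{section}

\begin{document}

\title[Toda shock waves in two dimensions]{Toda shock waves in two space dimensions: the dispersionless limit and Mach reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-scale behavior of the two-dimensional Toda lattice for arbitrary bounded initial data with a macroscopic profile. The dispersionless limit exists for all times, before and after shocks form, and is given by an explicit concave maximization problem. In particular, every Riemann problem with finitely many sectors has a self-similar long-time limit, and the averaged profile of a Toda shock wave is stable under transverse perturbations. For two shocks colliding at an angle we compute the wave front exactly and prove that Mach reflection occurs if and only if an explicit inequality holds. The proof uses non-intersecting random walks in place of inverse scattering.
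\end{abstract}

\maketitle

\section{Introduction}

The two-dimensional Toda lattice (\cite{mik}) is the system
\begin{equation}\label{toda}
\pa_t^2q_n-\pa_y^2q_n=\E^{r_n}-\E^{r_{n-1}},\quad r_n=q_{n+1}-q_n,\quad (n,y,t)\in\Z\times\R\times\R_+ .
\end{equation}
We prescribe measurable initial data
\begin{equation}\label{ini}
r_n(y,0)=r_n^0(y),\quad \pa_tq_n(y,0)=v_n^0(y),\qquad |r_n^0(y)|,\,|v_n^0(y)|\le\Lambda,
\end{equation}
and normalize $q_0(y,0)=0$. If the data do not depend on $y$, then $a(n,t)=\frac12\E^{r_n/2}$ and $b(n,t)=\frac12\pa_tq_n$ solve the usual Toda lattice in Flaschka's variables. The Toda shock problem concerns data for which these variables tend to $(\frac12,0)$ as $n\to+\infty$ and to constants $(a,b)$ with $b+2a<-1$ as $n\to-\infty$.

This one-dimensional problem is well understood. Bloch and Kodama \cite{bk} treated it by Whitham's method, and Venakides, Deift and Oba \cite{vdo} by the method of Lax and Levermore \cite{ll}. Egorova, Michor and Teschl \cite{emt} found the leading term in all principal regions. Together with Pryimak \cite{empt} they proved that in the modulation region the solution is a modulated elliptic wave up to an error $O(t^{-1})$. The wave front travels with speed
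\begin{equation}\label{xicr}
\xi_{cr}=\frac{\sinh B}{B},\qquad \cosh B=2a-b .
\end{equation}
For slowly varying data, large-scale limits were obtained by Deift and McLaughlin \cite{dm} and, for random data of small density, by Aggarwal and Nicoletti \cite{an}. All of these works rest on the spectral theory of a Jacobi operator.

\subsection{Shock waves in two dimensions}
When the data depend on $y$, the Lax operator is no longer a self-adjoint operator in one variable, and much less is known. Formally, long waves obey the dispersionless equation $Q_{tt}-Q_{yy}=(\E^{Q_x})_x$, whose solutions break (\cite{ms}). What happens afterwards has mainly been studied by modulation theory, see \cite{abw} for the Kadomtsev--Petviashvili (KP) equation.

The basic example is the collision of two oblique shocks. Either their fronts simply cross (regular reflection), or a third, faster front appears between them (Mach reflection). This transition was found for solitary waves by Miles \cite{mil} and for dispersive shocks of the KP equation by Biondini, Bivolcic and Hoefer \cite{bbh}. Calabrese, Biondini, Chong and Kevrekidis \cite{cbck} recently studied such wedge problems for the two-dimensional Toda lattice. On the rigorous side, a special steplike solution of the cylindrical Toda equation is analyzed in \cite{cmr}. We know of no earlier theorem that gives the dispersionless limit beyond breaking for a general class of data in two space dimensions.

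\subsection{The variational problem}
Let
\[
q_n^{lin}(y,t)=\frac{q_n(y-t,0)+q_n(y+t,0)}2+\frac12\int_{y-t}^{y+t}v_n^0(s)\,ds .
\]
By Duhamel's formula, \eqref{toda} takes the form
\begin{equation}\label{duh}
q_n=q_n^{lin}+F_n-F_{n-1},\qquad
F_n(y,t)=\frac12\int_0^t\int_{y-t+t'}^{y+t-t'}\E^{r_n(y',t')}\,dy'dt' .
\end{equation}
By a solution we mean a solution of \eqref{duh} for which $F$ is bounded on bounded time intervals. It exists globally and is unique (Corollary~\ref{cor:gwp}). The lattice at rest, $r=0$, has $F_n=t^2/2$.

For $c\ge0$ and $j\in\R$ put
\begin{equation}\label{sigma}
\sigma(c,j)=\inf_{B\in\R}(c\cosh B-Bj)=\sqrt{c^2+j^2}-j\arsinh\frac jc ,
\end{equation}
so that $\sigma(0,0)=0$ and $\sigma(0,j)=-\infty$ for $j\ne0$. The function $\sigma$ is concave, homogeneous of degree one, increasing in $c$ and even in $j$.

Fix $(x,y,t)$ with $t>0$ and let $\Omega=\R\times(y-t,y+t)$, with coordinates $(z,s)$. We call $h\in W^{1,1}(\R^2)$ \emph{admissible} if $h=0$ outside $\Omega$ and $0\le\sgn(x-z)h_z\le1$. Given bounded measurable functions $R,P$ on $\R^2$, define
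\begin{equation}\label{action}
\cS[h]=\iint_\Omega\Big[\sigma\Big(\E^{R/2}\,\frac{\sin\pi|h_z|}{\pi},\,h_s\Big)-\frac12Ph_z\Big]dz\,ds,\qquad
\cF(x,y,t)=\sup_h\cS[h],
\end{equation}
where the supremum is over admissible $h$. We set $\cF(x,y,0)=0$.

\subsection{Main results}
Consider a family of data \eqref{ini}, indexed by a parameter $N\to\infty$, with $\Lambda$ independent of $N$. We suppress $N$ in the notation.

\begin{theorem}\label{thm:main}
Suppose that $r^0_{\lceil Nx\rceil}(Ny)\to R(x,y)$ and $v^0_{\lceil Nx\rceil}(Ny)\to P(x,y)$ in $L^1_{loc}(\R^2)$. Then the supremum in \eqref{action} is attained, and
\begin{equation}\label{limF}
N^{-2}F_{\lceil Nx\rceil}(Ny,Nt)\to\cF(x,y,t)
\end{equation}
locally uniformly on $\R^2\times[0,\infty)$. Moreover, $N^{-1}q_{\lceil Nx\rceil}(Ny,Nt)$ converges in $L^1_{loc}$ to
\[
Q(x,y,t)=\frac12\int_0^x\big(R(z,y-t)+R(z,y+t)\big)dz+\frac12\int_{y-t}^{y+t}P(x,s)\,ds+\pa_x\cF(x,y,t).
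\]
\end{theorem}

Consequently $r_n$, $\pa_tq_n$ and $\E^{r_n}$, in the same scaling, converge in the sense of distributions to $Q_x$, $Q_t$ and $\cF_{tt}-\cF_{yy}$. No smoothness, smallness, monotonicity or decay of the data is assumed. Taking $N=t$ we obtain the long-time behavior of all two-dimensional Riemann problems.

\begin{corollary}\label{cor:riemann}
Let $R,P$ be constant on each of finitely many sectors with vertex at the origin, and let the data \eqref{ini} satisfy
\[
\lim_{N\to\infty}\frac1{N^2}\sum_{|n|\le N}\int_{-N}^N\big(|r_n^0(y)-R(n,y)|+|v_n^0(y)-P(n,y)|\big)dy=0 .
\]
Then $t^{-2}F_n(y,t)=\cF(\frac nt,\frac yt,1)+o(1)$ as $t\to\infty$, uniformly for $(\frac nt,\frac yt)$ in compact sets.
\end{corollary}

For a planar step this says that the averaged profile of the Toda shock wave of \cite{empt} is unchanged by any bounded transverse perturbation of vanishing mean size.

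Now consider the wedge
\begin{equation}\label{wedge}
(R,P)(x,y)=\begin{cases}(0,0),&x>\kappa|y|,\\ (R_1,P_1),&x<\kappa|y|,\end{cases}\qquad\kappa>0 .
\end{equation}
Put $g=\sigma(\E^{R_1/2},\kappa)-\frac12P_1$ and assume $g>\sigma(1,\kappa)$. This is the condition under which each side of the wedge emits a front that is faster than sound. The equation
\begin{equation}\label{Bpm}
\cosh B-\kappa B=g
\end{equation}
then has two roots $B_-<B_+$. They satisfy $|B_-|<B_+$, and $B_-<0$ if and only if $g>1$. Define
\[
\xi_o=\frac{\sinh B_+-\sinh B_-}{B_+-B_-},\qquad \xi_M=\frac{\sinh B_+}{B_+},\qquad
X(y,t)=\max\{\kappa|y|+\xi_ot,\ \xi_Mt\}.
\]

\begin{theorem}\label{thm:mach}
For the profile \eqref{wedge} the wave front is the curve $x=X(y,t)$. That is, for all $y\in\R$ and $t>0$ we have $\cF(x,y,t)=t^2/2$ if $x\ge X(y,t)$, and $\cF(x,y,t)>t^2/2$ for all $x<X(y,t)$ sufficiently close to $X(y,t)$.
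\end{theorem}

Ahead of the front the nonnegative quantity $\E^{r_n}-1-r_n$ therefore tends to zero in distributions, so that $r_n\to0$ strongly in $L^1_{loc}$.

The speeds $\xi_o$ and $\xi_M$ are the averages of $\cosh$ over $[B_-,B_+]$ and $[0,B_+]$. Hence $\xi_M>\xi_o$ exactly when $B_-<0$, and we obtain the following alternative.
\begin{itemize}
\item If $g\le1$, the two oblique fronts meet on the axis $y=0$ (regular reflection).
\item If $g>1$, they are joined by a straight stem of speed $\xi_M$ and length $2(\xi_M-\xi_o)t/\kappa$ (Mach reflection).
\end{itemize}
As $\kappa\to0$ we have $g\to2a-b$, where $a=\frac12\E^{R_1/2}$ and $b=\frac12P_1$, and both speeds tend to \eqref{xicr}. The threshold $B_-=0$ is the analog of Miles' resonance condition. We claim no priority for predicting this transition; the new point is its derivation from the initial value problem.

\subsection{Remarks on the method of proof}
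\begin{itemize}
\item Solutions of \eqref{toda} can be written through minors of an ordered exponential (Leznov and Saveliev \cite{ls}). We integrate along the initial surface and read these minors, following Karlin and McGregor \cite{km}, as partition functions of non-intersecting walks. The transverse variable $y$ serves as the time of the walks, and the initial data are their environment.
\item In the fully discrete setting, the corresponding link between the octahedron recurrence and domino tilings is known (\cite{spe}), and the model for \eqref{action} is the variational principle of Cohn, Kenyon and Propp \cite{ckp}. For a constant environment our walks appear in \cite{prs}, and the action is known in physics (\cite{ab,adsv}). We need continuous time and a rough environment, and give a direct proof. The upper bound comes from a gauge transformation and a trace inequality, and the lower bound from an explicit process on a ring (cf.\ \cite{ps}).
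\item The front is located by asking when it pays to pull a single path out of the undisturbed configuration. This is related to the tangent method of Colomo and Sportiello \cite{cs}.
\end{itemize}

\section{Statement of the path problem}\label{sec:paths}

In this section $C$ denotes constants depending only on $\Lambda$. Let $I\subset\Z$ be a finite interval. Let $H(s)$ be the Jacobi matrix on $I$ with diagonal entries $\frac12v_k^0(s)$ and with the entry $a_k(s)=\frac12\E^{r^0_k(s)/2}$ on the bond $(k,k+1)$. Define $W(s_-,s_+)$ by
\[
\pa_{s_+}W=WH(s_+),\quad W(s,s)=\mathbb I,\qquad\text{so that}\quad \pa_{s_-}W=-H(s_-)W .
\]
For $S,S'\subset I$ of equal cardinality let $Z_I(S,s_-;S',s_+)$ be the minor of $W$ with rows $S$ and columns $S'$.

We regard $S$ as a configuration of particles. The generator induced by $H$ on the exterior power has diagonal entries $\frac12\sum_{k\in S}v_k^0$. Its off-diagonal entry is $a_k$ if one particle jumps across the bond $(k,k+1)$ to an empty site, and zero otherwise. No signs occur, since such a jump preserves the order of the particles. By the Dyson series, $Z_I$ is the total weight of all trajectories $S(s)$ in $I$ from $S$ to $S'$. A trajectory with jumps across the bonds $(k_i,k_i+1)$ at the times $s_i$ has the weight
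\begin{equation}\label{weight}
\exp\Big(\frac12\int_{s_-}^{s_+}\sum_{k\in S(s)}v_k^0(s)\,ds\Big)\prod_ia_{k_i}(s_i)\,ds_i .
\end{equation}
In particular, we get lower bounds for $Z_I$ by concatenating trajectories in time, and by letting groups of particles move independently in disjoint intervals.

With $I_n=I\cap(-\infty,n]$ and $s_\pm=y\pm t$, put
\[
\tau_n=Z_I(I_n,s_-;I_n,s_+),\qquad F_n^I(y,t)=\log\tau_n-\frac12\int_{s_-}^{s_+}\sum_{k\in I_n}v_k^0(s)\,ds .
\]
By \eqref{weight}, $F_n^I$ is nonnegative and increases with $I$.

\begin{lemma}\label{lem:eq}
If $n,n+1\in I$, then $F_n^I$ satisfies the second equation in \eqref{duh} with $r_n=q_{n+1}^{lin}-q_n^{lin}+F^I_{n+1}-2F^I_n+F^I_{n-1}$.
\end{lemma}

\begin{proof}
Let $\tau_n'$ be the minor with rows $I_n$ and columns $I_{n-1}\cup\{n+1\}$. The equations for $W$ and the Desnanot--Jacobi identity give, almost everywhere,
\[
\pa_{s_+}F_n^I=a_n(s_+)\frac{\tau'_n}{\tau_n},\qquad
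\pa_{s_-}\frac{\tau_n'}{\tau_n}=-a_n(s_-)\frac{\tau_{n+1}\tau_{n-1}}{\tau_n^2}.
\]
Both $F_n^I$ and $\tau_n'$ vanish for $s_-=s_+$. It remains to integrate, using $ds_-ds_+=2\,dy\,dt$ and $4a_n(s_-)a_n(s_+)\tau_{n+1}\tau_{n-1}\tau_n^{-2}=\E^{r_n}$.
\end{proof}

\begin{lemma}\label{lem:gauge}
Let $\phi_k(s)$, $k\in I$, be Lipschitz functions. Let $\tilde H(s)$ be the Jacobi matrix with diagonal entries $\mu_k=\frac12v_k^0+\phi_k'$ and off-diagonal entries $a_k\cosh(\phi_{k+1}-\phi_k)$, and let $\tilde H_+$ be its positive part. Then
\begin{equation}\label{gauge}
F_n^I(y,t)\le\int_{s_-}^{s_+}\Big(\tr\tilde H_+(s)-\sum_{k\in I_n}\mu_k(s)\Big)ds .
\end{equation}
\end{lemma}

\begin{proof}
Regard $\phi$ as a diagonal matrix. The matrix $\tilde W(s)=\E^{-\phi(s_-)}W(s_-,s)\E^{\phi(s)}$ solves $\tilde W'=\tilde W(\E^{-\phi}H\E^{\phi}+\phi')$, and the symmetric part of this generator is $\tilde H$. On any exterior power, the eigenvalues of the operator induced by $\tilde H$ are sums of eigenvalues of $\tilde H$, each used at most once. They are therefore at most $\tr\tilde H_+$. Hence every minor of $\tilde W(s_+)$ is at most $\exp\int\tr\tilde H_+\,ds$. The minor with rows and columns $I_n$ equals $\tau_n\exp\int\sum_{k\in I_n}\phi_k'\,ds$.
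\end{proof}

We will use that a change of $\tilde H$ changes $\tr\tilde H_+$ by at most the sum of the absolute values of the changes of all entries. In particular, deleting a bounded bond costs $O(1)$.

\begin{corollary}\label{cor:gwp}
For all data \eqref{ini} there is a unique solution. It satisfies
\begin{equation}\label{apriori}
0\le F_n(y,t)=\sup_IF_n^I(y,t)\le Ct(1+t).
\end{equation}
\end{corollary}

\begin{proof}
Take $\phi_k=-(k-n)(s-y)/(1+t)$ in Lemma~\ref{lem:gauge}. The off-diagonal entries of $\tilde H$ are bounded by $C$. Delete two bonds at distance about $C'(1+t)$ from $n$. If $C'$ is large, the left block is positive and the right block is negative, so neither contributes to \eqref{gauge}. The middle block has $O(1+t)$ bounded entries. Thus $F_n^I\le Ct(1+t)$.

Now let $I\uparrow\Z$ in Lemma~\ref{lem:eq} and use dominated convergence. Uniqueness follows from Gronwall's inequality.
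\end{proof}

\section{Reduction to the variational problem}\label{sec:upper}

We work under the assumptions of Theorem~\ref{thm:main}. Until the proof of that theorem at the end of Section~\ref{sec:compl}, we fix $(x,y,t)=(0,0,1)$. Thus $\Omega=\R\times(-1,1)$, and we have to find the limit of $N^{-2}F_0(0,N)$. Put
\[
c(\rho)=\frac{\sin\pi\rho}\pi,\qquad \cE(\alpha,\mu)=\frac1\pi\int_0^\pi(\mu+\alpha\cos\theta)_+\,d\theta=\max_{0\le\rho\le1}\big(\alpha c(\rho)+\mu\rho\big).
\]
For a function $\phi(z,s)$, and for $m,j\in\R$ with $0\le\sgn(z)m\le1$, define
\[
f_\phi(m,j)=\sigma\big(\E^{R/2}c(|m|),j\big)+m\big(\tfrac12P+\phi_s\big)+j\phi_z .
\]
This function is concave in $(m,j)$. By \eqref{sigma},
\begin{equation}\label{fenchel}
\max_{m,j}f_\phi(m,j)=\cE\big(\E^{R/2}\cosh\phi_z,\ \sgn(z)(\tfrac12P+\phi_s)\big).
\end{equation}
Let $\cU[\phi]$ be the integral of \eqref{fenchel} over $\Omega$. Let $\Phi$ be the set of all $\phi$ with $\phi+zs\in C_c^\infty(\R^2)$. For $\phi\in\Phi$ the function \eqref{fenchel} is bounded and vanishes for large $|z|$.

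\begin{lemma}\label{lem:upper}
For every $\phi\in\Phi$ we have $\limsup N^{-2}F_0(0,N)\le\cU[\phi]$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:gauge} with $\phi_k(s)=N\phi(k/N,s/N)$ and any sufficiently large $I$. As in Corollary~\ref{cor:gwp}, the sites $|k|>\ell N$ do not contribute if $\ell$ is large.

On the remaining sites replace the data by $(R_0,P_0)(k/N,s/N)$, where $(R_0,P_0)$ is a continuous $L^1$-approximation of $(R,P)$ bounded by $\Lambda$. This changes the right side of \eqref{gauge} by at most $N^2$ times a constant multiple of the $L^1$-error, plus $o(N^2)$.

Next cut the matrix into blocks of a fixed size $M$ and freeze the entries in each block. This costs $O(N^2/M)+o(N^2)$. A block with diagonal $\mu$ and off-diagonal $\alpha/2$ has the eigenvalues $\mu+\alpha\cos\frac{\pi i}{M+1}$, $1\le i\le M$. The trace of its positive part is therefore $M\cE(\alpha,\mu)+O(1)$. Since $\cE(\alpha,\mu)-\mu=\cE(\alpha,-\mu)$, we obtain a Riemann sum for $\cU[\phi]$, computed with $(R_0,P_0)$. Now let $N\to\infty$, then $M\to\infty$, and then $(R_0,P_0)\to(R,P)$.
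\end{proof}

\begin{lemma}\label{lem:dual}
There is an admissible $h$ with $\cS[h]\ge u:=\inf_{\phi\in\Phi}\cU[\phi]$.
\end{lemma}

\begin{proof}
For $w=(m,j)\in L^1(\Omega)^2$ with $0\le\sgn(z)m\le1$, put $J(w,\phi)=\iint_\Omega f_\phi(m,j)$. This functional is affine in $\phi$, and $\sup_wJ(w,\phi)=\cU[\phi]$. It is concave in $w$ and upper semicontinuous by Fatou's lemma, hence weakly upper semicontinuous.

For every $K>0$ we have $\sigma(c,j)\le c\cosh K-K|j|$. Therefore $\phi^0=-zs$ satisfies
\[
f_{\phi^0}(m,j)\le(C_K-|z|)|m|-(K-1)|j| .
\]
Consider a superlevel set of $J(\cdot,\phi^0)$. Taking $K=2$ shows that $zm$ and $j$ are bounded in $L^1$ on this set. Taking $K$ large shows that $j$ is uniformly integrable and tight. The set is thus weakly compact.

Let $\varepsilon>0$ and $\phi^1,\dots,\phi^k\in\Phi$. There is a $w$ with $J(w,\phi^i)\ge u-\varepsilon$ for all $i$. Otherwise, separation of convex sets in $\R^k$ would give a convex combination $\phi$ of the $\phi^i$ with $\cU[\phi]\le u-\varepsilon$. By compactness there is a single $w$ with $J(w,\phi)\ge u$ for all $\phi\in\Phi$.

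An affine function that is bounded below is constant. Hence $m_s+j_z=0$ on $\R^2$, where $m$ and $j$ are extended by zero. In particular $\int m\,dz=0$ for almost every $s$. The function $h=\int_z^\infty m\,dz'$ then satisfies $\|h\|_{L^1}=\|zm\|_{L^1}$, $h_z=-m$ and $h_s=j$, so it is admissible. Finally, $\iint(m\phi^0_s+j\phi^0_z)=\iint(zh_z-sh_s)=0$. Hence $\cS[h]=J(w,\phi^0)\ge u$.
\end{proof}

\section{Solution of the local model problem}\label{sec:model}

The lower bound requires two estimates. The first controls the cost of rearranging a configuration.

\begin{lemma}\label{lem:connect}
Let $S=\{x_1<\dots<x_K\}$ and $S'=\{x'_1<\dots<x_K'\}$ be subsets of $I$. For $0<T\le|I|$,
\[
\log Z_I(S,s;S',s+T)\ge-C|I|T-\log\frac{C|I|}T\,\sum_i|x_i-x_i'|,\qquad C=C(\Lambda).
\]
\end{lemma}

\begin{proof}
Divide the time interval into $6|I|$ equal rounds. In the first $3|I|$ rounds we move particle $i$ to $\max\{x_i,x_i'\}$. Its jump from $k$ to $k+1$ takes place in round $k-2i+\mathrm{const}$. If particle $i+1$ ever occupies $k+1$, then it leaves this site one round earlier, so all jumps are allowed. In the remaining rounds we move the particles to the left in the same manner.

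Each jump may occur at any time within its round, and so contributes a factor at least $T/(C|I|)$. The exponential in \eqref{weight} is at least $\E^{-C|I|T}$.
\end{proof}

The second estimate concerns a cell in which the particles have density $\rho$ and current $j$. Put
\[
\cL(R,P;\rho,j)=\sigma\big(\E^{R/2}c(\rho),j\big)+\tfrac12P\rho .
\]

\begin{lemma}\label{lem:cell}
For every $\delta>0$ there are constants $C_1,C$, depending only on $\delta$ and $\Lambda$, with the following property. Let $M$ be large, $I=\{1,\dots,M\}$, $\frac12M^{3/4}\le T\le M^{3/4}$ and $p=\lceil C_1T\rceil$. Let $K=\rho M$ be an integer with $\delta\le\rho\le1-\delta$, let $|j|\le\delta^{-1}$, and let $|R_0|,|P_0|\le\Lambda$. Then there are configurations $S=\{x_i\}$ and $S'=\{x_i'\}$ in $I$, labeled increasingly by $p<i\le K-p$, such that
\begin{gather}
\sum_i\Big(\Big|x_i-\frac i\rho\Big|+\Big|x'_i-\frac{i+jT}\rho\Big|\Big)\le CM^{3/2},\label{cell1}\\
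\log Z_I(S,0;S',T)\ge MT\,\cL(R_0,P_0;\rho,j)-CM^{3/2}-Cd,\label{cell2}
\end{gather}
where $d=\sum_{k\in I}\int_0^T(|r_k^0-R_0|+|v_k^0-P_0|)\,ds$.
\end{lemma}

\begin{proof}
\emph{Step 1: A process on the ring.} Close $I$ to a ring by a bond $(M,1)$ on which $r^0=R_0$. For $S=\{x_1<\dots<x_K\}$ put
\[
\Psi(S)=\mathrm{const}\prod_{i<i'}\sin\frac{\pi(x_{i'}-x_i)}M>0,\qquad\sum_S\Psi(S)^2=1 .
\]
Up to a constant factor, $\Psi(S)$ is the determinant $\det(\E^{2\pi\mathrm ikx_i/M})$ with $k=-\frac{K-1}2,\dots,\frac{K-1}2$. This has two consequences.

First, $\Psi^2$ is a rotation invariant determinantal measure whose kernel is an orthogonal projection. The number of particles in an interval therefore has variance at most $M$.

Second, the sum of $\Psi(S')$ over all $S'$ obtained from $S$ by one jump to the right equals $\omega\Psi(S)$, where
\[
\omega=\frac{\sin\pi\rho}{\sin(\pi/M)}=Mc(\rho)+O(M^{-1}).
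\]
The same holds for jumps to the left. For a jump across $(M,1)$, the sign of the cyclic permutation is canceled by $\E^{2\pi\mathrm ik}=(-1)^{K-1}$.

Let $A=\E^{R_0/2}$ and choose $B$ with $Ac(\rho)\sinh B=j$. Consider the Markov chain in which a jump $S\to S'$ to the right or to the left has the rate $\frac12A\E^{\pm B}\Psi(S')/\Psi(S)$. The measure $\Psi^2$ is stationary, and we start the chain from it. The jumps to the right and to the left form independent Poisson processes with rates $\frac12A\E^{\pm B}\omega$. By rotation invariance, the mean rate of jumps across each bond is at most $C$.

Let $D$ be the number of jumps to the right minus the number of jumps to the left. In the constant environment $(R_0,P_0)$, the weight \eqref{weight} of a trajectory equals its probability multiplied by
\begin{equation}\label{RN}
\frac{\exp\big(\frac12P_0KT+A\omega T\cosh B-BD\big)}{\Psi(S(0))\Psi(S(T))}.
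\end{equation}

\emph{Step 2: Typical trajectories.} By the inequalities of Markov and Chebyshev, the following holds with probability at least $\frac12$:
\begin{itemize}
\item the increasingly ordered points $\tilde x_i\in I$ of $S(0)$ satisfy $\sum_i|\tilde x_i-i/\rho|\le CM^{3/2}$, and so do those of $S(T)$;
\item $|D-jMT|\le CM$;
\item at most $p$ jumps cross the bond $(M,1)$.
\end{itemize}
Call such trajectories good. Label the particles from left to right at time $0$. Let $\nu$ be the net number of jumps from $M$ to $1$. Summing the displacements of all particles gives $D=\nu M+O(M^{3/2})$, so that $\nu=jT+O(M^{1/2})$. The particles $p<i\le K-p$ never cross $(M,1)$, and particle $i$ ends at the $(i+\nu)$-th point of $S(T)$. Hence their initial and final positions satisfy \eqref{cell1}.

On good trajectories \eqref{RN} is at least $\exp(MT\cL(R_0,P_0;\rho,j)-CM)$, because $\Psi\le1$. Passing to the true environment multiplies the weight by $\E^Y$, where
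\[
Y=\frac12\int_0^T\sum_{k\in S(s)}(v_k^0-P_0)\,ds+\frac12\sum_i\big(r^0_{k_i}(s_i)-R_0\big).
\]
The bound on the jump rates gives $\mathbb E|Y|\le Cd$. By Jensen's inequality, conditioned on the good event, the good trajectories have total weight at least $\exp(MT\cL-CM-Cd)$.

\emph{Step 3: Opening the ring.} The weight of a trajectory is the product of the weights of the particles $p<i\le K-p$ and of the other $2p$ particles. Summing the second factor over all initial positions and motions, ignoring exclusion, gives at most $2^M\E^{CpT}\le\E^{CM^{3/2}}$. There are at most $4^M$ pairs $(S,S')$ of initial and final configurations of the first group. So some pair arising from a good trajectory satisfies \eqref{cell2}.
\end{proof}

\section{Completion of the asymptotic analysis}\label{sec:compl}

Let $\chi$ be the indicator function of $\{z<0\}$. An admissible $h$ defines a density $\rho=\chi-h_z\in[0,1]$ and a current $j=h_s$. They satisfy
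\[
\rho_s+j_z=0,\qquad \cS[h]=\iint_\Omega\big(\cL(R,P;\rho,j)-\tfrac12P\chi\big).
\]

\begin{lemma}\label{lem:approx}
Let $h$ be admissible with $\cS[h]>-\infty$.
\begin{enumerate}
\item[(a)] $\cS[h]$ is a limit of values of $\cS$ at admissible functions with compact support in $\Omega$.
\item[(b)] Suppose $h$ has compact support in $(1-\ell,\ell-1)\times(-1,1)$. Let $\zeta_\eta$ be a radial mollifier of radius $\eta/2$, and put $\rho_\eta=(1-\eta)\rho*\zeta_\eta+\eta/2$ and $j_\eta=(1-\eta)j*\zeta_\eta$. Then
\[
\liminf_{\eta\to0}\int_{-1}^1\int_{-\ell}^\ell\big(\cL(R,P;\rho_\eta,j_\eta)-\tfrac12P\chi\big)dz\,ds\ge\cS[h].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating \eqref{sigma} gives
\begin{equation}\label{split}
\sigma(\E^{R/2}c,j)=\sigma(c,j)+\frac12\int_0^R\sqrt{\E^{R'}c^2+j^2}\,dR' .
\end{equation}
Hence $\cL(R,P;\rho,j)$ is the sum of the concave function $\cL_0(\rho,j)=\sigma(c(\rho),j)$ and a remainder. The remainder is continuous in $(\rho,j)$ and bounded by $C(1+|j|)$. Its integral over a bounded set is therefore continuous under $L^1$-convergence of $(\rho,j)$.

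(a) The function $\operatorname{ess\,sup}_sh(z,s)$ is nonincreasing as $z$ moves away from $0$, and it is bounded by the integrable function $\int|h_s|\,ds$. So it tends to zero as $|z|\to\infty$. For $\theta>0$, the function $(h-\theta)_+$ is thus admissible and has bounded support. Its action tends to $\cS[h]$ as $\theta\to0$, by dominated convergence.

Next replace $h(z,s)$ by $h(z,s/(1-\theta))$. This turns $\iint\sigma(c(\rho),j)$ into $\iint\sigma((1-\theta)c(\rho),j)$, which converges as $\theta\to0$ by \eqref{split}. The integral of the remainder converges as well.

(b) By concavity and $\cL_0(\frac12,0)>0$, we have $\iint\cL_0(\rho_\eta,j_\eta)\ge(1-\eta)\iint\cL_0(\rho,j)$. The integral of the remainder converges.
\end{proof}

\begin{lemma}\label{lem:lower}
For every admissible $h$ we have $\liminf N^{-2}F_0(0,N)\ge\cS[h]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:approx}(a) we may assume that $h$ is as in part (b) of that lemma. Changing $\ell$ by $O(1/N)$, we may assume that $\ell N$ is an integer. Let $I=(-\ell N,\ell N]\cap\Z$. By \eqref{apriori} it suffices to bound $F_0^I$ from below.

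Fix a small $\eta$ and a continuous approximation $(R_0,P_0)$ of $(R,P)$ bounded by $\Lambda$. The functions $\rho_\eta$ and $j_\eta$ are smooth and satisfy the continuity equation. Moreover, $\frac\eta2\le\rho_\eta\le1-\frac\eta2$ and $\int_{-\ell}^\ell\rho_\eta\,dz=\ell$. Define $X_i(s)$ by
\[
N\int_{-\ell}^{X_i(s)/N}\rho_\eta(z,s/N)\,dz=i-\tfrac12,\qquad 1\le i\le\ell N .
\]
Since $X_{i+1}-X_i>1$, the points $\lceil X_i(s)\rceil$ form a configuration $S_s\subset I$. We construct trajectories that stay close to $S_s$.

\emph{Step 1: The ends of the time interval.} At the times $s=\pm(1-\frac\eta2)N$, the configuration $S_s$ differs from $I_0$ by a total displacement $O(\eta)N^2$, with a constant depending on $\ell$. By Lemma~\ref{lem:connect}, the first and the last time interval of length $\eta N/2$ contribute at least $-O(\eta\log\frac1\eta)N^2$ to $\log\tau_0$. From now on constants may depend on $\eta$.

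\emph{Step 2: One slab.} Put $M=\lfloor N^{1/2}\rfloor$ and $M'=\lfloor M^{4/5}\rfloor$. Divide the remaining time into equal slabs $[s,s+T+2]$ with $\frac12M^{3/4}\le T\le M^{3/4}$. Divide $I$ into cells of $M$ sites, separated by buffers of $M'$ sites. At the two ends of $I$ use buffers of length between $M'$ and $3M$.

Consider a cell $\{k_0+1,\dots,k_0+M\}$, and suppose that $S_s$ has the particles $i_0+1,\dots,i_0+K$ in it. Let $\rho=K/M$ and $j=j_\eta(k_0/N,s/N)$. Since $M^2\le N$, Taylor's formula gives $\rho=\rho_\eta(k_0/N,s/N)+O(1/M)$ and
\[
X_{i_0+i}(s+s')=k_0+\frac{i+js'}\rho+O(1),\qquad 1\le i\le K,\quad 0\le s'\le T+2 .
\]
During the time $[s+1,s+T+1]$, let the particles $i_0+i$ with $p<i\le K-p$ move inside the cell between the two configurations provided by Lemma~\ref{lem:cell}. For the constants in that lemma we take the values of $(R_0,P_0)$ at $(k_0/N,s/N)$.

All other particles stay at rest in the buffers. There is room for them, because a buffer of length $L\ge M'$ has to hold at most $(1-\frac\eta2)L+O(T)$ particles. Their number is $o(N)$, so they contribute $-o(NT)$ to the logarithm of the weight.

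By \eqref{cell1}, the resulting configurations at the times $s+1$ and $s+T+1$ differ from $S_s$ and $S_{s+T+2}$ by a total displacement
\[
O\Big(\frac NM\big(M^{3/2}+M'^2\big)+M^2\Big)=O(NM^{3/5}).
\]
We make these two rearrangements in the first and the last unit of time. By Lemma~\ref{lem:connect} they cost $O(NM^{3/5}\log N)=o(NT)$.

\emph{Step 3: Summation.} Add \eqref{cell2} over all cells and slabs. The terms $M^{3/2}$ add up to $o(N^2)$, and the main terms form a Riemann sum. Thus
\begin{multline*}
\liminf N^{-2}F_0^I(0,N)\ge\int_{-1}^1\int_{-\ell}^\ell\big(\cL(R_0,P_0;\rho_\eta,j_\eta)-\tfrac12P\chi\big)dz\,ds\\
-C_\eta\|(R,P)-(R_0,P_0)\|_{L^1}-O\big(\eta\log\tfrac1\eta\big).
\end{multline*}
Here we used that $j_\eta=0$ during the two intervals of Step~1, so that they contribute $O(\eta)$ to the integral. Let $(R_0,P_0)\to(R,P)$, then let $\eta\to0$, and apply Lemma~\ref{lem:approx}(b).
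\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:upper}, \ref{lem:dual} and \ref{lem:lower} give
\[
\limsup N^{-2}F_0(0,N)\le\inf_\Phi\cU\le\sup_h\cS[h]\le\liminf N^{-2}F_0(0,N).
\]
So all these quantities are equal, and the function $h$ of Lemma~\ref{lem:dual} is a maximizer.

Now let $(n_N,y_N,t_N)/N\to(x,y,t)$. If $t>0$, translate the data by $(n_N,y_N)$ and use $t_N$ as the large parameter. The rescaled data converge in $L^1_{loc}$ to $(R,P)(x+t\,\cdot,y+t\,\cdot)$, and rescaling $h$ gives $N^{-2}F_{n_N}(y_N,t_N)\to\cF(x,y,t)$. If $t=0$, the same follows from \eqref{apriori}. This proves that \eqref{limF} holds locally uniformly.

To treat $q_n$, define $T_n$ by $T_0=F_0$ and
\[
T_n-T_{n-1}=q_n(y,t)-\tfrac12\big(q_n(y-t,0)+q_n(y+t,0)\big).
\]
Let $u_N(x,y,t)$ be the piecewise linear interpolation in $x=n/N$ of $N^{-2}T_n(Ny,Nt)$. By \eqref{duh} and \eqref{limF}, $u_N$ converges locally uniformly to $\cF+\frac12\int_0^x\int_{y-t}^{y+t}P$.

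We have $T_{n+1}-2T_n+T_{n-1}\le\E^{r_n}+\Lambda$. By \eqref{duh} and \eqref{apriori}, the positive part of the measure $\pa_x^2u_N$ therefore has locally bounded mass in $(x,y,t)$. Testing against a cutoff function shows that $|\pa_x^2u_N|$ has locally bounded mass as well. Now use the inequality
\[
\|\pa_xu\|_{L^1}\le2\varepsilon^{-1}\|u\|_{L^1}+\varepsilon\|\pa_x^2u\|,
\]
where the last norm is the total variation and the norms on the right are taken over a slightly larger set. Applied to $u=u_N-u_{N'}$, it shows that $\pa_xu_N$ converges in $L^1_{loc}$. Since $N^{-1}q_{\lceil Nx\rceil}(Ny,0)\to\int_0^xR(z,y)\,dz$ in $L^1_{loc}$, the proof is complete.
\end{proof}

Corollary~\ref{cor:riemann} is the case in which the data do not depend on $N$, with $N=t$.

\section{The wave front in the wedge problem}\label{sec:front}

In this section we prove Theorem~\ref{thm:mach}. We return to a general point $(x,y,t)$ and use $f_\phi$ and \eqref{fenchel} with $\sgn(z-x)$ in place of $\sgn z$. Let $V=\{z>\kappa|s|\}$ be the undisturbed region. Its boundary consists of the \emph{lower leg} $z=-\kappa s$, $s\le0$, and the \emph{upper leg} $z=\kappa s$, $s\ge0$.

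By \eqref{Bpm}, the point $(\kappa,\xi_o)$ is the average of $(\sinh B,\cosh B)$ over $[B_-,B_+]$. It therefore lies strictly between this convex arc and its chord. In particular $\xi_o>\sqrt{1+\kappa^2}$. Hence, for $x\ge X(y,t)$ and also for slightly smaller $x$, the closed disc $\mathcal D$ with center $(x,y)$ and radius $t$ lies in $V$.

\emph{Step 1: The lattice at rest.} Put
\[
\beta(s)=-\artanh\frac{s-y}t,\qquad \phi^*(z,s)=\beta(s)(z-x).
\]
The function $\beta$ decreases from $+\infty$ to $-\infty$, and $\phi^*_s=-t^{-1}(z-x)\cosh^2\beta$. We call the left half of $\pa\mathcal D$ \emph{the arc}. It is given by $z=x-t/\cosh\beta(s)$, and to the left of it $\phi^*_s\ge\cosh\phi^*_z$.

For $R=P=0$, the maximum of $f_{\phi^*}$ is attained at $(m_0,j_0)$, which vanishes outside $\mathcal D$ and in $\mathcal D$ is given by
\[
m_0=\rho_0-\mathbf 1_{z<x},\qquad j_0=c(\rho_0)\sinh\beta,\qquad \rho_0=\frac1\pi\arccos\frac{(z-x)\cosh\beta}t .
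\]
Differentiation gives $\pa_sm_0+\pa_zj_0=0$. So $(m_0,j_0)=(-\pa_zh_0,\pa_sh_0)$ for an admissible $h_0$ supported in $\mathcal D$. Since $\int_0^\infty\cE(\alpha,-\mu)\,d\mu=\alpha^2/8$, we find
\begin{equation}\label{free}
\iint_{\mathcal D}\max f_{\phi^*}=\int_{y-t}^{y+t}\frac t4\,ds=\frac{t^2}2 .
\end{equation}
Also $\iint(m_0\phi^*_s+j_0\phi^*_z)=0$, because $\int m_0\phi^*dz\to0$ as $s\to y\pm t$. Therefore $\cS[h_0]=t^2/2$, and $\cF(x,y,t)\ge t^2/2$.

Introduce
\[
\lambda_B(z,s)=Bz+s\cosh B,\qquad G(B)=-Bx-y\cosh B+t\sinh B .
\]
Then $\phi^*=G(\beta)+\lambda_\beta$, and on the arc
\begin{equation}\label{mono}
\pa_B\big(G(B)+\lambda_B\big)=t\,\frac{\cosh(B-\beta)-1}{\cosh\beta}\ge0 .
\end{equation}
The line $\mathcal T_B=\{G'(B)+z+s\sinh B=0\}$ is tangent to the arc at the point where $\beta=B$. From \eqref{Bpm} we get
\begin{equation}\label{gains}
\begin{aligned}
G(B_+)-G(B_-)&=(B_+-B_-)(\xi_ot-\kappa y-x),\\
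G(-B_-)-G(-B_+)&=(B_+-B_-)(\xi_ot+\kappa y-x),\\
G(B)-G(-B)&=2(t\sinh B-Bx).
\end{aligned}
\end{equation}

Finally we record growth rates with respect to $s$. Along the lower leg, $\lambda_B$ grows at the rate $\cosh B-\kappa B$, which is at least $g$ unless $B\in(B_-,B_+)$. Along the upper leg the rate is $\cosh B+\kappa B$, which is at least $g$ unless $B\in(-B_+,-B_-)$. Along either leg, $\phi^*$ grows at least as fast as $\lambda_B$ with $B=\beta(s)$.

\emph{Step 2: Ahead of the front.} Let $x\ge X(y,t)$. We construct a function $\psi$ on $\Omega$ with the following properties:
\begin{enumerate}
\item[(i)] $\psi=\phi^*$ on the arc and to the right of it;
\item[(ii)] $\frac12P+\psi_s\ge\E^{R/2}\cosh\psi_z$ almost everywhere to the left of the arc;
\item[(iii)] $\psi$ is locally Lipschitz, except that to the left of the arc it may jump upwards at finitely many times $s$.
\end{enumerate}
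Suppose that $\psi$ is given, and let $h$ be admissible with compact support in $\Omega$. Put $m=-h_z$ and $j=h_s$, so that $m\le0$ for $z<x$. Integration by parts and (iii) give $\iint(m\psi_s+j\psi_z)\ge0$. By (i), (ii) and \eqref{fenchel}, $\max f_\psi$ vanishes outside $\mathcal D$. Hence $\cS[h]\le\iint f_\psi(m,j)\le t^2/2$ by \eqref{free}. Lemma~\ref{lem:approx}(a) then yields $\cF(x,y,t)=t^2/2$.

In the part of $\overline V$ to the left of the arc we define $\psi$ by truncating $\phi^*$ between barriers of the form $\mathrm{const}+\lambda_B$. That is, $\psi=\max\{\psi^{low},\min\{\phi^*,\psi^{up}\}\}$, where $\psi^{low}$ is the largest lower barrier and $\psi^{up}$ is the smallest upper barrier in use at time $s$. Then (ii) holds in $V$, since it holds for $\phi^*$ and for each $\lambda_B$. We will also arrange that
\begin{enumerate}
\item[(iv)] along both legs $\psi$ grows at a rate at least $g$.
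\end{enumerate}

\emph{The case $g\le1$.} Here $B_-\ge0$. While $\beta\in[B_-,B_+]$, use the lower barrier $G(B_+)+\lambda_{B_-}$ and the upper barrier $G(B_+)+\lambda_{B_+}$. While $\beta\in[-B_+,-B_-]$, use the lower barrier $G(-B_+)+\lambda_{-B_+}$ and the upper barrier $G(-B_+)+\lambda_{-B_-}$. At all other times put $\psi=\phi^*$.

In each pair the barriers are correctly ordered in $V$. By \eqref{gains} we have $G(B_+)\le G(B_-)$ and $G(-B_-)\le G(-B_+)$, so \eqref{mono} gives (i). At the start of each of the two time intervals $\phi^*$ lies below the upper barrier, and at the end it lies above the lower barrier. Hence all jumps are upwards.

During the first interval both barriers equal $G(B_+)+gs$ on the lower leg. On the upper leg only parameters $B\ge0$ occur, and these are not in $(-B_+,-B_-)$. The second interval is symmetric, and at all other times $\beta$ avoids both exceptional intervals. This proves (iv).

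\emph{The case $g>1$.} Here $0<-B_-<B_+$. Since $x\ge X(y,t)$ and $\sinh B/B$ is increasing for $B>0$, \eqref{gains} shows that there is a number $G_*$ with
\[
\max\{G(B_+),G(-B_-)\}\le G_*\le\min\{G(B_-),G(-B_+)\}.
\]
For $B\in\{B_+,-B_-\}$, use $G_*+\lambda_B$ as an upper barrier while $\beta\le B$. For $B\in\{B_-,-B_+\}$, use it as a lower barrier while $\beta\ge B$.

In $V$ each lower barrier lies below each upper barrier, and \eqref{mono} gives (i). An upper barrier lies above $\phi^*$ at the moment when it is introduced, and a lower barrier lies below $\phi^*$ at the moment when it is removed. So $\psi$ is continuous.

On the lower leg we have $\lambda_{-B_+}\le\lambda_{B_-}=gs=\lambda_{B_+}\le\lambda_{-B_-}$. Thus $\psi=G_*+gs$ there while $\beta\in[B_-,B_+]$. At all other times $\psi$ equals one of $\phi^*$, $G_*+gs$ and $G_*+\lambda_{-B_+}$, and each of these grows at a rate at least $g$. The upper leg is symmetric. This proves (iv).

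In both cases we extend $\psi$ to the complement of $V$ as follows. Define $B_1$ by $\E^{R_1/2}\sinh B_1=\kappa$ and put
\[
\psi(z,s)=\psi(\kappa|s|,s)-\sgn(s)B_1(z-\kappa|s|),\qquad z<\kappa|s| .
\]
By (iv) and the definition of $g$,
\[
\psi_s\ge g+\kappa B_1=\E^{R_1/2}\cosh B_1-\tfrac12P_1,
\]
which is (ii). The additional jump at $s=0$ equals $-2B_1z\ge0$. So (iii) holds as well.

\emph{Step 3: A criterion for $\cF>t^2/2$.} Let $z=\gamma(s)$ be a piecewise linear path that starts and ends on the arc and otherwise stays to the left of it, in $\overline V$. Define its gain by
\[
\Gamma(\gamma)=\int\Big(\sigma\big(\E^{R/2},\gamma'\big)-\frac12P-\frac d{ds}\phi^*(\gamma(s),s)\Big)ds ,
\]
where on the legs we use the values $(R_1,P_1)$. We claim that $\Gamma(\gamma)>0$ implies $\cF(x,y,t)>t^2/2$.

Shift the path slightly to the left, and join its ends to interior points of $\mathcal D\cap\{z<x\}$ by short segments of bounded slope. The new path, again denoted by $\gamma$, meets $\pa V$ and $\pa\mathcal D$ in finitely many points. The integral $\Gamma$ over its part outside $\mathcal D$ is still positive.

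Let $z=\bar\gamma(s)$ be the chord joining its endpoints. Let $\delta_\varepsilon$ be a mollifier on $\R$, and put
\[
k(z,s)=\int_{-\infty}^z\big(\delta_\varepsilon(z'-\gamma(s))-\delta_\varepsilon(z'-\bar\gamma(s))\big)dz',
\]
with $k=0$ outside the time interval of $\gamma$. The function $k$ is Lipschitz and has compact support in $\Omega$. Near the chord, $|m_0|$ is bounded away from zero. Hence, for small $\varepsilon$ and $\theta>0$, the function $h_0+\theta k$ is admissible and has finite action. Moreover,
\[
\cS[h_0+\theta k]-\cS[h_0]=\iint\big(f_{\phi^*}(m_0-\theta k_z,\,j_0+\theta k_s)-f_{\phi^*}(m_0,j_0)\big).
\]
Divide by $\theta$ and let $\theta\downarrow0$. By concavity the integrand converges monotonically. Inside $\mathcal D$ the limit is zero, because $(m_0,j_0)$ is an interior maximum. Outside $\mathcal D$, by the homogeneity of $\sigma$, the limit is
\[
\delta_\varepsilon(z-\gamma)\big(\sigma(\E^{R/2},\gamma')-\tfrac12P-\phi_s^*-\gamma'\phi^*_z\big).
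\]
For small $\varepsilon$ the integral of this function is positive. This proves the claim.

\emph{Step 4: Behind the front.} By symmetry we may assume $y\le0$. We use two paths.
\begin{itemize}
\item The \emph{oblique path} leaves the arc along $\mathcal T_{B_+}$, follows the lower leg, and returns along $\mathcal T_{B_-}$.
\item The \emph{Mach path} leaves the arc along $\mathcal T_{B_+}$, follows the lower and then the upper leg, and returns along $\mathcal T_{-B_+}$.
\end{itemize}
On each piece, $\sigma(\E^{R/2},\gamma')-\frac12P$ is the derivative of the corresponding $\lambda_B$ along the path. Hence the two gains are $G(B_+)-G(B_-)$ and $G(B_+)-G(-B_+)$. By \eqref{gains}, they are positive for $x<\kappa|y|+\xi_ot$ and for $x<\xi_Mt$, respectively. It remains to show that the relevant path exists.

The line $\mathcal T_B$ meets the line $z=-\kappa s$ at the time $s(B)=-G'(B)/(\sinh B-\kappa)$. This happens after its tangency with the arc if $B=B_+$, and before it if $B=B_-$. So the oblique path exists if $s(B_+)<s(B_-)<0$. Similarly, the Mach path exists if $G'(B_+)>0$ and $G'(-B_+)>0$. These are open conditions, so it suffices to check them at $x=X(y,t)$. We use that $G'(B)=t\cosh B-y\sinh B-x$ is convex or monotone, so that its sublevel sets are intervals.

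Suppose first that $x=\kappa|y|+\xi_ot\ge\xi_Mt$. Then
\[
G'(B)=t(\cosh B-\xi_o)-y(\sinh B-\kappa),\qquad s(B_\pm)=y-t\,\frac{\cosh B_\pm-\xi_o}{\sinh B_\pm-\kappa}.
\]
Since $(\kappa,\xi_o)$ lies below the chord mentioned at the start of this section, $s(B_+)<s(B_-)$. The inequality $s(B_-)<0$ is equivalent to $G'(B_-)<0$. For $g\le1$ this follows from $\cosh B_-<\xi_o$ and $y\le0$.

For $g>1$, note that $G(B_+)=G(B_-)$, so $G'$ takes negative values in $(B_-,B_+)$. If $G'(B_-)\ge0$, then $G$ is increasing on $(-\infty,B_-]$, and so $G(-B_+)<G(B_-)=G(B_+)$. This contradicts $x\ge\xi_Mt$.

Suppose next that $x=\xi_Mt>\kappa|y|+\xi_ot$. Then $g>1$, and \eqref{gains} gives
\[
G(-B_-)<G(-B_+)=G(B_+)<G(B_-).
\]
If $G'(-B_+)\le0$, then on $[-B_+,B_+]$ the function $G$ first decreases and then increases. This forces $G(B_-)<G(B_+)$. If $G'(B_+)\le0$, then $G$ first increases and then decreases, which forces $G(-B_-)>G(B_+)$. Both are impossible, so the Mach path exists. Theorem~\ref{thm:mach} is proved. \qed

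\section{Discussions}

Our results concern the displacement at leading order, the averages of the strain, the velocity and the force, and the position of the front. They are weaker than the one-dimensional asymptotics of \cite{empt} in two respects. We do not identify the oscillations behind the front, and we give no rate of convergence. It is natural to expect modulated finite gap waves behind the front, with two phases where two shocks overlap, but we have not proved this.

The argument of Section~\ref{sec:front} uses the special form \eqref{wedge} only in the choice of barriers and paths. For any profile that vanishes on $\mathcal D$ and to the right of it, a function with the properties (i)--(iii) shows that $\cF=t^2/2$ at the given point. We expect that the diffraction of a shock at a convex corner, and the collision of shocks of unequal strength, can be treated in the same way.

Finally, the positivity of the weights \eqref{weight} is essential for the proof. The KP-II equation arises from \eqref{toda} as a formal long wave limit, but our estimates are not uniform in that limit. Its small dispersion limit for general data is therefore not settled here.

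\end{document}
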